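\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtcolorbox{graybox}{colback=black!10,boxrule=0pt,arc=0pt}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\yes}{\mathsf{YES}}
\newcommand{\no}{\mathsf{NO}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\load}{\mathrm{load}}
\newcommand{\Matched}{\mathsf{Matched}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Beating a 2/3-Approximation of Maximum Matching\\ Requires $n^{4/3}$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Behnezhad, Roghani, and Rubinstein showed that estimating the maximum matching size of an $n$-vertex bipartite graph within a factor $2/3+\Omega(1)$ takes $n^{1.2-o(1)}$ adjacency list queries. We raise this bound to $\Omega(n^{4/3})$. More generally, we prove that $\Omega(\Delta\min\{\Delta,n^{1/3}\})$ queries are needed on graphs of maximum degree $\Delta$. The proof is a coupling that remains valid when the algorithm finds polynomially many cycles.

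We also give an algorithm for bipartite graphs that, for all fixed $\eta\in(0,1]$ and $\eps>0$, obtains a $(2/3+\Omega(\eta),\eps n)$-approximation with $\Ot(\Delta\min\{\Delta,\sqrt n\}^{1+\eta})$ queries. Hence the exponent of the lower bound is optimal for every polynomial degree bound $\Delta\le n^{1/3}$. Without a degree bound, the right exponent of $n$ lies between $4/3$ and $3/2$.
\end{abstract}

\section{Introduction}

How much of a graph $G$ must be read in order to estimate the size $\mu(G)$ of its maximum matching? We study this question in the \emph{adjacency list} model, where a query returns the degree of a vertex or the $i$-th entry of its arbitrarily ordered list of neighbors. An estimate $\widetilde\mu$ is a \emph{$(c,\eps n)$-approximation} if $c\,\mu(G)-\eps n\le\widetilde\mu\le\mu(G)$, where $n$ is the number of vertices.

\subsection{Known Bounds}

An almost $1/2$-approximation takes $\Ot(n)$ time \cite{Beh21}, and a slightly better ratio takes $O(n^{1+\eps})$ time \cite{BRRS23}. A $0.51$-approximation takes $\Ot(n^{3/2})$ time \cite{MRT25}. Ratios close to $2/3$ were obtained in $n^{2-\Omega(1)}$ time in \cite{BRR23a,BKS23a}. For bipartite graphs, Behnezhad, Roghani, and Rubinstein \cite{BRR23a} passed $2/3$, with an exponent barely below two. For maximum degree $\Delta$, additive error $\eps n$ is achievable with $\Delta^{O(1/\eps^2)}$ queries \cite{YYI09}. Cohen and Roghani \cite{CR26} recently improved this to $\Delta^{O(1/\eps)}$ on bipartite graphs.

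Parnas and Ron \cite{PR07} proved that every constant ratio needs $\Omega(n)$ queries. The first super-linear bound is the main theorem of \cite{BRR23a}: ratio $2/3+\Omega(1)$ needs $n^{1.2-o(1)}$ queries. Later work gave bounds of $\Delta^{\Omega(1/\eps)}$ \cite{BRR23b} and $n^{2-\delta}$ \cite{BRR24,ABRR25}, but these concern ratios close to one. Shah \cite{Sha26} treats non-adaptive algorithms. To our knowledge, the exponent $1.2$ at ratio $2/3$ has not been improved.

\subsection{Our Results}

\paragraph{The Lower Bound:} Our main result improves this exponent and covers all degree bounds.

\begin{graybox}
\begin{theorem}\label{thm:lb}
For every fixed $\alpha\in(0,1/3]$ there are $\eps>0$ and $\Delta_0$ such that the following holds whenever $\Delta_0\le\Delta\le n$. A randomized algorithm that returns a $(2/3+\alpha,\eps n)$-approximation with probability at least $2/3$ on $n$-vertex bipartite graphs of maximum degree at most $\Delta$ must make
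\[
\Omega_\alpha\big(\Delta\cdot\min\{\Delta,n^{1/3}\}\big)
\]
adjacency list queries, even under the promise $\mu(G)=\Theta(n)$. In particular, a $(2/3+\alpha)$-approximation without a degree bound requires $\Omega_\alpha(n^{4/3})$ queries.
\end{theorem}
\end{graybox}

\paragraph{The Upper Bound:} Our second result shows that Theorem~\ref{thm:lb} is essentially tight for a polynomial range of degrees.

\begin{graybox}
\begin{theorem}\label{thm:ub}
For all fixed $\eta\in(0,1]$ and $\eps>0$ there is an algorithm that, given an $n$-vertex bipartite graph of maximum degree at most $\Delta$, returns a $(2/3+\eta/70,\eps n)$-approximation with probability $1-o(1)$ using
\[
\Ot\big(\Delta\cdot\min\{\Delta,\sqrt n\}^{1+\eta}\big)
\]
adjacency list queries.
\end{theorem}
\end{graybox}

Here $\Ot$ hides a constant and a power of $\log n$, both of which depend on $\eta$ and $\eps$.

Suppose that $\Delta=n^a$ with $0<a\le1/3$. Then every ratio above $2/3$ needs $\Omega(\Delta^2)$ queries, and for every $\eta>0$ some ratio above $2/3$ is achieved with $\Ot(\Delta^{2+\eta})$ queries. So the exponent of beating $2/3$ is exactly two in this range.

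For larger degrees the two theorems do not meet. For $\Delta=n$ they place the exponent of $n$ in $[4/3,3/2]$, whereas \cite{BRR23a} placed it in $[1.2,2)$. We do not determine it.

\subsection{Further Related Works and Implications}

\paragraph{Local Computation Algorithms:} A local computation algorithm for matching yields a size estimator after $O(1)$ invocations. So beating $2/3$ in that model takes $\Omega(\Delta^2)$ probes per invocation when $n\ge\Delta^3$.

\paragraph{Dynamic Algorithms:} A common way to maintain the matching size is to call a sublinear estimator once every $\eps n$ updates; see \cite{BRR23a,BKS23b}. With a black-box adjacency list estimator, this approach needs amortized time $\Omega(n^{1/3})$ to beat $2/3$.

\section{Our Techniques}

\subsection{The Lower Bound of Theorem~\ref{thm:lb}}

We keep the architecture of \cite{BRR23a}. There are vertices of types $A$, $B$, and $S$. A sparse graph matches $B$ to $S$, and a graph of degree about $d$ joins $A$ to $B$. The task is to detect a sparse graph inside $A$. A small fraction of $B$--$B$ edges makes correlations between types decay along paths. Padding, as in \cite{PR07}, makes each informative edge cost about $\Delta/d$ queries.

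We want to show that $m\approx d^2$ informative edges do not suffice. The analysis of \cite{BRR23a} needs the explored graph to be an induced forest, which forces $d^5\lesssim n$. We allow cycles. The fact that a cycle harms only nearby edges was exploited in the recursive construction of \cite{BRR24}, whose approximation gap is very small. Here we use it without any loss in the gap.

Our coupling draws the type of a vertex only when an answer depends on it. This happens at an edge to $S$ and at an edge that closes a cycle, so about $m/d+m^2/n$ times. To draw a type we walk towards the root of the exploration tree, and correlation decay stops the walk after $O(1)$ expected steps. (This is the familiar resampling view of broadcasting on trees \cite{EKPS00}.) Each step distinguishes the two input distributions with probability $O(1/d)$. The total advantage is $O(m/d^2+m^2/(dn))$, which permits $d\approx n^{1/3}$.

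For this argument the types must be independent, and the degrees must reveal nothing. We get both from a switching gadget in the spirit of \cite{ER18}.

\subsection{The Algorithm of Theorem~\ref{thm:ub}}

The algorithm refines a partition of the vertices in phases. For every set of pairs of classes, it runs greedy matching on a sample of the corresponding edges. Edges whose endpoints stay unmatched form a sparser graph, as in filtering \cite{LMSV11}, and can later be sampled at a higher rate. The cost is controlled by the greedy oracle of \cite{Beh21} and by multi-scale sampling similar to \cite{KMNT20}.

Fix a vertex cover, and let $p_j(v)$ be its density in the class of $v$ in phase $j$. For a random vertex this is a martingale. An energy increment argument in the style of \cite{FK99} shows that an edge $uv$ with $p_j(u)+p_j(v)<1$ is usually sparsified in phase $j$. With about $\Delta^2$ queries we can afford twice as many phases as an edge can be sparsified. So a typical matching edge has $p_j(u)+p_j(v)\gtrsim1$ in half of the phases. A martingale inequality (Lemma~\ref{lem:mart}) turns this into the ratio $2/3$, and a few more phases give a strict gain. Gradually revealed vertex labels play a related role in the streaming lower bounds of \cite{AJX26}.

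When $\Delta>\sqrt n$, we first reduce the degree to about $\sqrt n$. We do so by classifying $\Ot(\sqrt n)$ sampled vertices and passing this information to their neighbors. The algorithm of \cite{BRR23a} uses sampled vertices in a similar way.

\section{Preliminaries}

\paragraph{Notation:} We write $x_+=\max\{x,0\}$. For a fractional matching $f$, let $\load_f(v)=\sum_{e\ni v}f_e$. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for a constant $c$ that is as large as needed. We use Chernoff bounds, and K\"onig's theorem that a bipartite graph has a vertex cover of size $\mu(G)$.

\paragraph{Random Greedy Matching:} Given distinct arrival times $z(e)$, the greedy algorithm processes the edges in order of arrival and takes each edge whose endpoints are both unmatched. The following fact is standard.

\begin{lemma}\label{lem:sparse}
Suppose that the arrival times are independent. Fix a vertex $v$, a time $y$, and a set of edges at $v$, each of which arrives by time $y$ with probability at least $\pi$. W.h.p., either $v$ is matched by time $y$, or only $O(\log n/\pi)$ edges of the set lead to vertices that are unmatched at time $y$.
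\end{lemma}
\begin{proof}
Let $W$ be the set of vertices unmatched at time $y$ when greedy is run without $v$. It is independent of the arrival times at $v$. If $v$ is unmatched at time $y$, then the two runs agree up to time $y$, and no edge from $v$ to $W$ has arrived. If the given set contains $r$ edges to $W$, the latter event has probability at most $(1-\pi)^r$.
\end{proof}

The procedure $\Matched(u,z)$ decides whether $u$ is matched before time $z$. It scans the edges $uw$ that arrive before $z$, in order of arrival. It answers yes at the first edge for which $\Matched(w,z(uw))$ answers no. If there is no such edge, it answers no. Answers are cached within one top-level call.

\begin{proposition}[{\cite[Theorem 3.5]{Beh21}}]\label{prop:beh}
In an $n$-vertex graph of average degree $\bar d$ with a uniformly random edge order, $\Matched(v,\infty)$ correctly reports whether $v$ is matched. For a uniformly random $v$, it makes $O(\bar d\log n)$ recursive calls in expectation.
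\end{proposition}

\section{The Lower Bound}

In this section we prove Theorem~\ref{thm:lb}.

\subsection{The Input Distribution}

Set
\[
\eps=\frac1{\lceil100/\alpha\rceil},\quad \lambda=\frac{32}{\eps^2},\quad L=\Big\lfloor\frac{\eps\Delta}{10}\Big\rfloor,\quad d=\big\lfloor\eps\min\{L,n^{1/3}\}\big\rfloor,\quad \rho=\frac d\eps.
\]
Let $N$ be the largest multiple of $\rho^2$ that is at most $n/3$. For large $\Delta_0$ we have $N\ge n/4$, $d\ge\lambda$, $d^3\le N$, and $\rho\le L\le\eps N$.

\paragraph{The core:} There are $N$ left core vertices $V$ and $N$ right core vertices $U$. Each independently gets type $A$, $B$, or $S$, with probabilities proportional to $1-\eps$, $1$, and $1$. We also use these letters for the sets of vertices of each type. Conditioned on not being $S$, a type has distribution
\[
\pi_A=\frac{1-\eps}{2-\eps},\qquad \pi_B=\frac1{2-\eps}.
\]
Let $\kappa=\pi_B/2\ge1/4$, and define
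\[
q(A,A)=0,\qquad q(A,B)=q(B,A)=1/2,\qquad q(B,B)=\eps/2.
\]

Draw independent uniform bijections $\sigma_1,\dots,\sigma_d:V\to U$. The \emph{candidate} $(v,i)$ has endpoints $v$ and $\sigma_i(v)$. Each candidate is independently \emph{rare} with probability $\lambda/d$. It is then declared \emph{on} or \emph{off}, using its own independent coin, as follows.
\begin{itemize}[itemsep=0pt]
\item If an endpoint is in $S$, the candidate is on exactly when it is rare and its other endpoint is in $B$.
\item If the endpoints have types $a,b\in\{A,B\}$, it is on with probability $q(a,b)$. There is one exception: in the $\yes$ distribution, a rare candidate of this kind is on with probability $\kappa$, whatever $a$ and $b$ are.
\end{itemize}
The $\no$ distribution does not have this exception. Two candidates are \emph{parallel} if they have the same endpoints. A candidate is \emph{live} if it is on and no parallel candidate of smaller index is on.

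\paragraph{The switches:} For each $i\in[d]$ take $N/\rho^2$ disjoint copies of $K_{\rho,\rho}$ on new \emph{switch} vertices. These copies have $N$ edges in total. Index them in a fixed way as $\{t_{v,i},t'_{v,i}\}$ for $v\in V$, with $t_{v,i}$ on the left. There are $\eps N$ switch vertices on each side. For a candidate $(v,i)$ with $w=\sigma_i(v)$, the graph $G$ gets the two edges
\[
\{v,w\},\ \{t_{v,i},t'_{v,i}\}\quad\text{if it is live},\qquad\qquad \{v,t'_{v,i}\},\ \{t_{v,i},w\}\quad\text{otherwise}.
\]
In both cases each of the four vertices gets one edge, which we call its \emph{slot} for this candidate. A core vertex has $d$ slots, and a switch vertex has $\rho$ slots.

\paragraph{The padding:} On each side, split the core and switch vertices in a fixed way into as few groups of size at most $L/\eps$ as possible. Join each group completely to $L$ new \emph{padding} vertices on the other side. This adds at most $\eps(1+\eps)N+L\le3\eps N$ vertices per side. Add isolated vertices to reach $n$ in total, and order every adjacency list uniformly at random.

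\subsection{Basic Properties of the Input Distribution}

The graph $G$ is bipartite. It is simple, because live candidates are not parallel and different indices $i$ use different switch vertices. All degrees are fixed in advance and are at most $\Delta$. In particular, degree queries are useless.

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, we have $\mu(G)\ge(1-4\eps)N$ in the $\yes$ distribution and $N/2\le\mu(G)\le(2/3+9\eps)N$ in the $\no$ distribution.
\end{lemma}
\begin{proof}
With probability $1-o(1)$, the number of vertices of each type on each side is within $o(N)$ of its mean. In the $\no$ distribution, $B$ together with the switch and padding vertices is a vertex cover. Its size is at most $2N/(3-\eps)+8\eps N+o(N)\le(2/3+9\eps)N$.

Call a candidate \emph{good} if it is rare and its coin, viewed as a uniform number in $[0,1]$, is at most $\kappa$. This has probability at least $\lambda/(4d)$, independently of the types, the bijections, and the other candidates. A good candidate between $B$ and $S$ is always on. In the $\yes$ distribution, so is a good candidate inside $A$.

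Fix $X\subseteq V$ and $Y\subseteq U$, each of size at least $\eps N$. For each $i$, expose $\sigma_i$ on $\lceil\eps N/2\rceil$ vertices of $X$, one at a time. Each lands in $Y$ with conditional probability at least $\eps/2$. So the probability that no good candidate joins $X$ to $Y$ is at most
\[
\Big(1-\frac{\eps\lambda}{8d}\Big)^{d\eps N/2}\le e^{-2N}.
\]
By a union bound over at most $4^N$ pairs, with probability $1-o(1)$ all such pairs are joined.

Now take maximal matchings of good candidates between $B\cap V$ and $S\cap U$, between $S\cap V$ and $B\cap U$, and, in the $\yes$ case, between $A\cap V$ and $A\cap U$. Each leaves fewer than $\eps N$ vertices unmatched on one of its sides. The endpoints of a candidate that is on are adjacent in $G$, so both lower bounds follow.
\end{proof}

\subsection{From Queries to Probes}

A \emph{probing algorithm} is given the set $S$. A \emph{probe} names a core vertex $x$ and an index $i$. It returns the other endpoint $y$ of the candidate of index $i$ at $x$, and whether that candidate is on. We may assume that no candidate is probed twice.

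Given the answers so far, the unprobed parts of the bijections are independent and uniform. So during the first $m\le N/2$ probes,
\begin{equation}\label{eq:uniform}
\text{the returned vertex $y$ is uniform in a known set of at least $N/2$ vertices.}
\end{equation}

\begin{lemma}\label{lem:reduce}
Let $1\le m\le N/2$. An algorithm that makes $Q$ queries to $G$ can be simulated with at most $m$ probes, in such a way that in each distribution the simulation fails with probability at most $4\rho Q/(Lm)+2md/N$.
\end{lemma}
\begin{proof}
The simulator chooses the random orders of the lists itself, and it knows all padding edges. When a query hits a slot, it probes the corresponding candidate and answers as if ``on'' meant ``live''. This is correct unless the candidate is parallel to another one. By \eqref{eq:uniform} and the independence of the bijections, a probed candidate is parallel to another with conditional probability at most $2d/N$.

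It remains to count probes. Assume that no query is repeated. Each of the first $L/2$ queries to a vertex hits a slot with conditional probability at most $2\rho/L$. At most $2Q/L$ vertices receive more queries than that, and each has at most $\rho$ slots. So the expected number of probes is at most $4\rho Q/L$. We stop the simulation if it needs more than $m$ probes, and apply Markov's inequality.
\end{proof}

\subsection{Correlation Decay}

The probabilities $q$ were chosen so that
\begin{equation}\label{eq:balance}
\sum_b\pi_b\,q(a,b)=\kappa\qquad\text{for both }a=A\text{ and }a=B.
\end{equation}
Suppose that a candidate obeying $q$ joins a vertex of type $a$ to a vertex whose type is freshly drawn from $\pi$. By \eqref{eq:balance}, its state (on or off) is independent of $a$. Given the state, the new type has distribution
\[
K_{\rm on}(a,b)=\frac{\pi_b\,q(a,b)}{\kappa},\qquad K_{\rm off}(a,b)=\frac{\pi_b\,(1-q(a,b))}{1-\kappa}.
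\]
We have $K_{\rm on}(A,B)=1$, $K_{\rm on}(B,B)=\eps$, and $K_{\rm off}(a,B)\ge1/4$. Hence for each state $s$ there are distributions $K'_s(a,\cdot)$ such that
\begin{equation}\label{eq:reset}
K_s(a,\cdot)=\eps\cdot\mathbf 1_{\{B\}}+(1-\eps)K'_s(a,\cdot).
\end{equation}
That is, with probability $\eps$ the new type can be drawn without knowing $a$.

\subsection{Indistinguishability of the $\yes$ and $\no$ Distributions}

\begin{lemma}\label{lem:couple}
For an algorithm that makes at most $m\le N/2$ probes, the total variation distance between its transcripts in the two distributions is at most
\[
\frac{\lambda^2m}{\eps d^2}+\frac{6\lambda m^2}{\eps dN}.
\]
\end{lemma}
\begin{proof}
We draw $S$ first and generate the rest of the instance while the algorithm runs. A vertex is \emph{touched} if it is an endpoint of an earlier probe. Touched vertices outside $S$ are arranged in a rooted forest.

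On a probe at $x$, draw $y$ as in \eqref{eq:uniform}. If $x\notin S$ is untouched, make it a root. Then distinguish three cases.
\begin{enumerate}[itemsep=2pt]
\item \emph{One of $x,y$ is in $S$.} If $y\notin S$ is untouched, make it a root. Toss the rarity coin. If the candidate is rare and has an endpoint outside $S$, \emph{evaluate} that endpoint, and answer on exactly when its type is $B$. Otherwise answer off.
\item \emph{$x,y\notin S$ and $y$ is untouched.} Answer on with probability $\kappa$, and make $y$ a child of $x$. Do not toss the rarity coin or draw any type yet.
\item \emph{$x,y\notin S$ and $y$ is touched.} Evaluate $x$ and $y$, toss the rarity coin, and answer according to the input distribution.
\end{enumerate}
To evaluate a vertex $u$, return its type if it has already been drawn. Otherwise, if $u$ is a root, draw its type from $\pi$. If $u$ is a child, let $s$ be the state of the candidate to its parent, and toss the rarity coin of that candidate. In the $\yes$ process, if the candidate is rare, draw the type of $u$ from $\pi$. In all other cases, give $u$ type $B$ with probability $\eps$. With the remaining probability, evaluate the parent, obtaining a type $a$, and draw the type of $u$ from $K'_s(a,\cdot)$.

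We check that this generates the correct transcripts. Suppose first that every vertex is evaluated as soon as it enters the forest. Cases 1 and 3 then follow the definition of the input. In Case 2, by \eqref{eq:balance}, the candidate is on with probability $\kappa$, regardless of its rarity and of the type of $x$. By \eqref{eq:reset}, the type of $y$ then has the correct conditional law. Finally, the random choices that determine the type of a vertex from that of its parent affect no answer until the process above evaluates that vertex. Postponing these choices therefore does not change the transcript.

Run the $\yes$ and $\no$ processes with the same randomness. Call a rarity coin \emph{critical} if it is tossed in Case 3 or inside an evaluation. The processes agree until a critical coin comes up rare. Each critical coin does so with probability $\lambda/d$, independently of the past. So the distance is at most $\lambda/d$ times the expected number of critical coins in the $\no$ process.

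Case 1 starts at most $\lambda m/d$ evaluations in expectation. At most $m$ vertices are touched on each side, so by \eqref{eq:uniform} Case 3 occurs at most $2m^2/N$ times in expectation. After each coin, an evaluation stops with probability at least $\eps$, so it tosses at most $1/\eps$ coins in expectation. The expected number of critical coins is thus at most
\[
\frac1\eps\Big(\frac{\lambda m}d+\frac{4m^2}N\Big)+\frac{2m^2}N,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Since $n\le4N$ and $\alpha\ge100\eps$, we have $(2/3+\alpha)(1-4\eps)N-\eps n>(2/3+9\eps)N$. By Lemma~\ref{lem:gap}, an algorithm as in the theorem gives a test whose acceptance probabilities in the two distributions differ by at least $1/3-o(1)$.

Suppose that the algorithm makes $Q$ queries. Let $m=\lfloor\delta d^2\rfloor$ for a small constant $\delta=\delta(\eps)$. Lemmas~\ref{lem:reduce} and~\ref{lem:couple} give
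\[
\frac13-o(1)\le\frac{8\rho Q}{Lm}+\frac{4md}N+\frac{\lambda^2m}{\eps d^2}+\frac{6\lambda m^2}{\eps dN}.
\]
As $d^3\le N$, the last three terms sum to at most $1/10$ when $\delta$ is small enough. Hence $Q=\Omega(Lm/\rho)=\Omega_\alpha(Ld)=\Omega_\alpha(\Delta\min\{\Delta,n^{1/3}\})$.
\end{proof}

\section{Beating a 2/3-Approximation in Bipartite Graphs}

In this section we prove Theorem~\ref{thm:ub}. The notation is independent of the previous section, and $V$ now denotes the whole vertex set. We may assume that the bipartition is known. Otherwise we use the bipartite double cover, which consists of two copies of $G$, and halve the output. We may also assume that $\eps\le1/2$.

Fix the constants
\[
\beta=\frac1{\lceil6/\eps\rceil},\quad \gamma=\frac{\beta^3}{1000},\quad k=\Big\lceil\frac{100}{\eta\beta^4}\Big\rceil,\quad \ell=\Big\lfloor\frac{\eta k}2\Big\rfloor,\quad m=k+\ell,\quad s=k+2\ell.
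\]
Let $b\ge1$ be the least integer with $2^{bk}\ge\min\{\Delta,\sqrt n\}$. Put $R=2^b$ and $D=R^k$, so that $D=\Theta(\min\{\Delta,\sqrt n\})$.

A function $h:V\to[0,1]$ is a \emph{witness} for a fractional matching $f$ if $\|h-\load_f\|_1\le2\gamma n$. Every vertex cover $C$ of $G$ satisfies $\ip{\load_f}{\mathbf 1_C-\frac12}\ge0$, and therefore
\begin{equation}\label{eq:witness}
\ip h{\mathbf 1_C-\tfrac12}\ge-\gamma n.
\end{equation}
The algorithm collects constantly many witnesses and minimizes the size of a cover subject to these constraints.

\subsection{Two Subroutines}

We need a weighted form of Proposition~\ref{prop:beh}. The scan in $\Matched(u,z)$ \emph{stops} at the arrival time of the edge at which it answers yes, or at $z$ if it answers no. The \emph{charge} of the call is one plus this time, or one if the answer was cached.

\begin{lemma}\label{lem:charge}
Let $1\le x\le R$. Let $F$ be a graph of maximum degree $\Ot(x)$ whose arrival times are independent and uniform in $[0,x]$. For a uniformly random vertex $v$, the expected total charge of $\Matched(v,x)$ and its recursive calls is $\Ot(x)$.
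\end{lemma}
\begin{proof}
By Proposition~\ref{prop:beh}, the top-level call and the calls of charge at most two contribute $\Ot(x)$.

For a power of two $y<x$, let $F_y$ consist of the edges whose endpoints are both unmatched at time $y$. Given the edges that have arrived by time $y$, the order on $F_y$ is uniform. By Lemma~\ref{lem:sparse}, $F_y$ has maximum degree $\Ot(x/y)$ w.h.p.

A recursive call $\Matched(w,z(uw))$ is made only when $u$ is unmatched before time $z(uw)$. So its scan passes time $y$ only if $uw\in F_y$. A call along an edge outside $F_y$ leads to no calls along $F_y$, and it does not end a scan at a vertex that is unmatched at time $y$ unless the edge is in the matching; such an edge would lie in $F_y$. The calls along $F_y$ are therefore exactly those of the procedure run on $F_y$. By Proposition~\ref{prop:beh}, there are $\Ot(x/y)$ of them in expectation. Hence the calls that stop in $(y,2y]$ contribute $\Ot(x)$. Sum over $y$.
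\end{proof}

The second subroutine is a sampled version of the peeling algorithm of \cite{PR07}.

\begin{lemma}\label{lem:activate}
Suppose that $\Delta>D$. Let $P$ and $P'$ be sets of left and right vertices, given by a membership test. With $\Ot(n/D)$ tests and $\Ot(n\Delta/D)$ queries, we can write down sets $\widehat P,\widehat P'$ of left and right vertices and a function $\widehat h:V\to\{0,\gamma,2\gamma,\dots,1\}$ such that w.h.p.:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $G[\widehat P\cup\widehat P']$ has maximum degree $\Ot(D)$;
\item $h=\widehat h\cdot\mathbf 1_{P\cup P'}$ is a witness for a fractional matching of $G[P\cup P']$;
\item $|P\setminus\widehat P|+|P'\setminus\widehat P'|\le4\|h\|_1+o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=P\cup P'$. We run stages $i=0,\dots,I$, where $I=\lceil\log_2(\Delta/D)\rceil$, with weights $\omega_i=2^i/(4\Delta)$. Every vertex of $G$ has a counter, initially zero. It is \emph{open} in a stage if its counter is at most $1/4$ at the start of that stage. Let $d_i(v)$ be the number of open neighbors of $v$ that lie in $W$.

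In stage $i$, sample each vertex independently with probability $\min\{1,\omega_i\log^6n\}$. Read the lists of the sampled vertices and test their membership in $W$. This gives an unbiased estimate $\widetilde d_i(v)$ of $d_i(v)$ for every $v$. Each open vertex adds $\omega_i\widetilde d_i(v)$ to its counter.

We claim that w.h.p.\ every open $v$ has $\omega_id_i(v)\le2/3$ and $\omega_i|\widetilde d_i(v)-d_i(v)|\le1/\log^2n$. The first bound implies the second by a Chernoff bound. The first is clear for $i=0$. For $i>0$, openness gives $\omega_{i-1}\widetilde d_{i-1}(v)\le1/4$, so by induction $\omega_id_i(v)\le2\omega_{i-1}d_{i-1}(v)\le2/3$. In particular, all counters end below $11/12+o(1)$.

Give each edge of $G[W]$ the sum of the weights of the stages in which both its endpoints are open. On $W$, the resulting loads are within $O(1/\log n)$ of the counters, so this is a fractional matching. Rounding the counters up to multiples of $\gamma$ defines $\widehat h$ and proves (ii).

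Let $X$ be the set of vertices whose final counter is at most $1/4$, and let $X_L$ be its left part. Then $|W\setminus X|\le4\|h\|_1$. Each vertex of $X$ has at most $2/(3\omega_I)\le3D$ neighbors in $X\cap W$, so at most $3Dn$ edges join $X_L$ to $X\cap P'$.

Using a fresh sample of $\Ot(n/D)$ vertices, choose $\widehat P'$ so that it contains every right vertex with at most $D\log n$ neighbors in $X_L$, and none with more than $4D\log n$. It misses at most $3n/\log n$ vertices of $X\cap P'$. Similarly, choose $\widehat P\subseteq X_L$ so that it contains every vertex of $X_L$ with at most $D\log^2n$ neighbors in $\widehat P'$, and none with more than $4D\log^2n$. It misses at most $4n/\log n$ vertices of $X_L$. This proves (i) and (iii).
\end{proof}

\subsection{The Algorithm}

The algorithm has rounds $a=1,\dots,k$. Round $a$ defines partitions $\cP^a_0,\dots,\cP^a_{2m}$ of $V$. Initially, every $\cP^0_j$ is the bipartition. The partitions are implicit: the class of a vertex is computed only on demand, as explained in Section~\ref{sec:cost}.

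\paragraph{Activation at the start of round $a$:} If $\Delta\le D$, all edges are \emph{active} and $\cP^a_0=\cP^{a-1}_0$. Otherwise, apply Lemma~\ref{lem:activate} to every pair $(P,P')$ of unions of left classes and of right classes of $\cP^{a-1}_s$. Record all the witnesses $h$. An edge is active in this round if it lies in one of the graphs $G[\widehat P\cup\widehat P']$. Obtain $\cP^a_0$ by refining $\cP^{a-1}_0$ according to the values of all the functions $\widehat h$.

Each active edge has a \emph{level} in $\{0,\dots,(k-1)b\}$, which is zero at the start of the round.

\paragraph{Phase $j=0,\dots,2m-1$ of round $a$:}
\begin{enumerate}[itemsep=2pt]
\item Every edge gets a fresh uniform rank $\xi(e)\in[0,1]$. An active edge whose level at the start of the phase is $r$ gets arrival time $z(e)=\xi(e)D/2^r$. Note that $D/2^r\ge R$.
\item For every set $\cS$ of pairs of classes of $\cP^a_j$, let $F_\cS$ consist of the active edges that join a pair in $\cS$ and have $z(e)\le R$. Let $M_\cS$ be its greedy matching.
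\item The phase has \emph{ticks} $i=1,\dots,b$. A vertex $v$ \emph{survives} tick $i$ for $\cS$ if it survived the earlier ticks of this phase for $\cS$, and $\Matched(v,2^i)$ on $F_\cS$ answers no within its budget. The budget for the total charge is $\log^2n$ times the bound of Lemma~\ref{lem:charge} for $x=2^i$.
\item In each tick, the level of an active edge increases by one, unless it is already maximal, if both its endpoints survive this tick for some $\cS$ that contains its pair of classes.
\item Let $Z_\cS$ be the set of vertices that do not survive tick $b$ for $\cS$, and record $\mathbf 1_{Z_\cS}$ as a witness for $M_\cS$. Let $\cP^a_{j+1}$ be the common refinement of $\cP^a_j$, $\cP^{a-1}_{j+1}$, and all the sets $Z_\cS$.
\end{enumerate}

By induction, the numbers of classes and of witnesses are bounded by constants that depend only on $\eta$ and $\eps$. Each $\cP^a_j$ refines all $\cP^{a'}_{j'}$ with $a'\le a$ and $j'\le j$. All witnesses are constant on the classes of the final partition $\cP^k_{2m}$.

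\paragraph{The estimate:} Classify $O(\log n)$ random vertices to get estimates $\widetilde n_X$ of the sizes of the classes $X\in\cP^k_{2m}$. W.h.p.\ we have $\sum_X|\widetilde n_X-|X||\le\gamma n$. Solve the linear program
\begin{equation}\label{eq:lp}
\min\sum_X\widetilde n_Xx_X\quad\text{s.t.}\quad 0\le x_X\le1,\qquad\sum_X\widetilde n_X\,h(X)\big(x_X-\tfrac12\big)\ge-2\gamma n\ \text{ for all recorded }h.
\end{equation}
Return its value minus $\gamma n$.

\subsection{Analysis of the Query Complexity}\label{sec:cost}

\begin{lemma}\label{lem:levels}
W.h.p., at every moment and for every $r\ge0$, the active edges of level at least $r$ form a graph of maximum degree $\Ot(D/2^r)$. Moreover, with probability $1-o(1)$, every $\mathbf 1_{Z_\cS}$ is indeed a witness for $M_\cS$.
\end{lemma}
\begin{proof}
The case $r=0$ follows from Lemma~\ref{lem:activate}(i), or from $\Delta\le D$. Suppose that an edge reaches level $r\ge1$ in tick $i$ of some phase. Then it began the phase at level $r-i$, and for some $\cS$ containing its pair of classes, both its endpoints are unmatched at time $2^i$. An edge of initial level $r-i$ arrives by time $2^i$ with probability $2^r/D$. By Lemma~\ref{lem:sparse}, each vertex has $\Ot(D/2^r)$ such edges. Sum over the $O(\log n)$ choices of phase, tick, and $\cS$.

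Consequently, the edges of $F_\cS$ that arrive by time $2^i$ have maximum degree $\Ot(2^i)$ w.h.p. Given this edge set, their arrival times are independent and uniform in $[0,2^i]$. By Lemma~\ref{lem:charge} and Markov's inequality, the expected number of vertices that ever exceed a budget is $O(n/\log n)$. The set $Z_\cS$ differs from $V(M_\cS)$ only in these vertices.
\end{proof}

The ranks are generated lazily, as in \cite{Beh21}. We claim that the edges at a vertex $u$ of rank at most $\pi$ can be listed with $\Ot(1+\pi\Delta)$ queries w.h.p. For each phase, keep the threshold $\pi_u$ up to which the ranks at $u$ have been generated, and store each generated edge at both endpoints. An edge $uv$ that has not been generated has a uniform rank in $(\tau,1]$, where $\tau=\max\{\pi_u,\pi_v\}$. To raise $\pi_u$ to $\pi$, query each position in the list of $u$ with probability $(\pi-\pi_u)/(1-\pi_u)\le\pi$. Thin the new edges found, so that each is retained with overall probability $(\pi-\tau)_+/(1-\tau)$. Give each retained edge a uniform rank in $(\tau,\pi]$. This is an exact simulation.

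\begin{lemma}\label{lem:cost}
W.h.p., the class of any vertex in $\cP^a_j$ can be computed with $\Ot(R^j\Delta/D)$ queries.
\end{lemma}
\begin{proof}
We use induction on the round, and number the ticks of a round $t=1,\dots,2mb$. The \emph{data} of a vertex through tick $t$ consist of its survival outcomes up to $t$ and its classes in $\cP^a_j$ for $jb\le t$. The data of the two endpoints determine the level of an active edge after tick $t$. Let $c(t)$ be the largest cost of computing these data. We show that $c(t)=\Ot(2^t\Delta/D)$. Activity and the classes of $\cP^a_0$ are stored explicitly, so $c(0)=0$.

Consider phase $j$, and put $t_0=jb$. We first explain how to list the edges of $F_\cS$ at a vertex $u$ that arrive by time $y$, where $1\le y\le R$. Compute the data of $u$ through $t_0$. Then treat each possible level $r\le t_0$ as follows.

List the edges at $u$ of rank at most $y2^r/D$, and keep the active ones. This costs $\Ot(y2^{t_0}\Delta/D)$ queries. For $t'=1,\dots,t_0$ in turn, compute the data through $t'$ of the other endpoint of each remaining edge. Discard the edge if its level after tick $t'$ is below $r-(t_0-t')$. At the end, keep the edges of level exactly $r$ that join a pair in $\cS$. Levels rise by at most one per tick, so no required edge is discarded.

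An edge examined in step $t'$ had level at least $r-(t_0-t')-1$ after tick $t'-1$. The ranks of the current phase are independent of these levels. By Lemma~\ref{lem:levels} and a Chernoff bound, step $t'$ examines $\Ot(y2^{t_0-t'})$ edges. The whole listing therefore costs
\[
\Ot(y2^{t_0})\cdot\Big(\frac\Delta D+\max_{t'\le t_0}\frac{c(t')}{2^{t'}}\Big).
\]

A scan is implemented by doubling $y$, so its cost is bounded by this expression with $y$ replaced by its charge. The budget in tick $t=t_0+i$ is $\Ot(2^i)$. The classes from the previous round cost $\Ot(2^t\Delta/D)$ by induction. Hence
\[
\frac{c(t)}{2^t}\le\Ot(1)\cdot\Big(\frac\Delta D+\max_{t'\le t_0}\frac{c(t')}{2^{t'}}\Big).
\]
This recurrence loses one polylogarithmic factor per phase, and the number of phases is constant.
\end{proof}

\subsection{A Martingale Inequality}

For $0\le j<2m$, define $g_j:[0,1]\to[0,1]$ by
\[
g_j(p)=\frac{p^2}{p^2+(1-p)^2}\quad(j<m),\qquad\qquad
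g_j(p)=\begin{cases}\dfrac p{2(1-p)}&p\le1/2\\[8pt]\dfrac{3p-1}{2p}&p\ge1/2\end{cases}\quad(j\ge m).
\]
Each $g_j$ is increasing and $2$-Lipschitz, and it satisfies $g_j(p)+g_j(1-p)=1$.

\begin{lemma}\label{lem:mart}
Let $\chi\in\{0,1\}$ be a random variable, let $\cF_0\subseteq\dots\subseteq\cF_{2m-1}$ be a filtration, and put $p_j=\E[\chi\mid\cF_j]$. There is a random variable $\theta\ge0$ such that
\[
\E\theta\le\tfrac43\,\E\chi\qquad\text{and}\qquad\E\Big[m\theta+\sum_{j<2m}\big(g_j(p_j)-\theta\big)_+\Big]\le\tfrac32m\,\E\chi.
\]
\end{lemma}
\begin{proof}
Let $q=p_m$, $\nu=q/(4-2q)$, and $\psi=q/(4-q)=\nu/(1+\nu)$. Define
\[
\theta_0=\max\Big\{\nu,\ \max_{j\ge m}\Big(1-\frac1{2p_j}\Big)\Big\},\qquad\theta_1=\frac12+\psi,\qquad\theta=(1-\chi)\theta_0+\chi\theta_1.
\]
Then $0\le\theta_0\le1/2\le\theta_1\le5/6$. The second claim of the lemma is the sum of the inequalities
\begin{align}
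\E\big[\chi\theta_1+(g_j(p_j)-\theta)_+\big]&\le\E\chi&&(j\ge m),\label{eq:late}\\
\E\big[(1-\chi)\theta_0+(g_j(p_j)-\theta)_+\big]&\le\tfrac12\E\chi&&(j<m).\label{eq:early}
\end{align}
To prove them, we condition on $\cF_j$ and write $p=p_j$ and $y=g_j(p)$. The case $p=0$ is trivial.

\paragraph{Proof of \eqref{eq:late}:} It suffices to show that
\[
p\max\{y,\theta_1\}+(1-p)\Big(y-\max\Big\{\nu,1-\frac1{2p}\Big\}\Big)_+\le p.
\]
If $y\ge\theta_1$, then $p\ge1/2$ and $y-(1-\frac1{2p})=\frac12$. The left side is then at most $py+(1-p)/2=p$.

Otherwise $p<1$. Put $w=p/(1-p)$. We have $y\le\nu+(1-\nu)^2w/2$. This is immediate for $w\le1$, where $y=w/2$, and it is the AM--GM inequality for $w\ge1$, where $y=1-1/(2w)$. Also $(1-\nu)^2/2\le1/2-\psi$, because $0\le\nu\le1/2$. Hence $(1-p)(y-\nu)_+\le p(1-\theta_1)$, as required.

\paragraph{Proof of \eqref{eq:early}:} Put $z=\sqrt{y(1-y)}$ and $\sigma=1/2-z$. The definition of $g_j$ gives $(1-p)y=pz$. So we must show that
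\begin{equation}\label{eq:goal}
\E\big[(1-\chi)(\theta_0-y)_++\chi(y-\theta_1)_+\ \big|\ \cF_j\big]\le p\sigma.
\end{equation}

\emph{Case $y\le1/2$.} The second term vanishes. Fix $t\in[0,1/2)$. At the first index $i\ge m$ with $1-1/(2p_i)>t$, we have $1-p_i\le(1-2t)p_i$. So, given $\cF_m$, the probability that such an index exists and $\chi=0$ is at most $(1-2t)q$. Integrating over $t$,
\begin{equation}\label{eq:max}
\E\big[(1-\chi)(\theta_0-y)_+\mid\cF_m\big]\le(1-q)(\nu-y)_++q\big(\tfrac12-\max\{\nu,y\}\big)^2.
\end{equation}
We claim that the right side is at most $q\sigma$. If $\nu\le y$, it equals $q(1/4-z^2)\le q\sigma$. If $\nu>y$, then $(1-q)/q=(1-2\nu)/(4\nu)$, and the right side divided by $q$ equals
\[
\frac12-\Big(\frac y{4\nu}+\nu(1-y)\Big)-(\nu-y)\Big(\frac12-\nu\Big).
\]
By AM--GM this is at most $1/2-z=\sigma$. Since $\E[q\mid\cF_j]=p$, we obtain \eqref{eq:goal}.

The same calculation with $y=0$ gives $\E[(1-\chi)\theta_0]\le\frac12\E\chi$. Together with $\theta_1\le5/6$, this proves the first claim of the lemma.

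\emph{Case $y>1/2$.} The first term vanishes. Put $u=(1-p)/p$ and $c=(1-u)/(1+u^2)$. Then
\[
z=\frac u{1+u^2},\qquad y-\frac12=c-\sigma,\qquad(1+u^2)c^2=2\sigma.
\]
For $q>0$, AM--GM gives $\psi\ge c-c^2/(4\psi)=c-c^2\big(\frac34+\frac{1-q}q\big)$. Therefore
\[
q\,(y-\theta_1)_+\le q\big(\tfrac34c^2-\sigma\big)_++(1-q)c^2,
\]
and this also holds for $q=0$. So the left side of \eqref{eq:goal} is at most $p\big[(\frac34c^2-\sigma)_++uc^2\big]$. The bracket is at most $\sigma$, because $uc^2=2z\sigma\le\sigma$ and $(\frac34+u)c^2\le(1+u^2)c^2=2\sigma$.
\end{proof}

\subsection{Analysis of the Approximation Ratio}

We condition on all the good events above. Let $x$ be an optimal solution of \eqref{eq:lp}, viewed as a function on $V$. Every recorded witness satisfies $\ip h{x-\frac12}\ge-3\gamma n$. Let $p^a_j(v)$ be the average of $x$ over the class of $v$ in $\cP^a_j$.

\begin{lemma}\label{lem:energy}
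Let $p$ and $p'$ be the class averages of $x$ for two partitions. Let $h$ be a recorded witness for $f$ that is constant on the classes of the second partition. If $p(u)+p(v)\le1-\beta$ for every edge $uv$ in the support of $f$, then
\[
\|h\|_1\le4\beta^{-2}\|p'-p\|_2^2+20\gamma n/\beta.
\]
\end{lemma}
\begin{proof}
The hypothesis gives $\ip{\load_f}{p-\frac12}\le-\frac\beta2\|\load_f\|_1$, so $\ip h{p-\frac12}\le-\frac\beta2\|h\|_1+2\gamma n$. On the other hand, $\ip h{p'-\frac12}=\ip h{x-\frac12}\ge-3\gamma n$. Using $0\le h\le1$ and AM--GM,
\[
\tfrac\beta2\|h\|_1-5\gamma n\le\ip h{p'-p}\le\tfrac\beta4\|h\|_1+\tfrac1\beta\|p'-p\|_2^2.\qedhere
\]
\end{proof}

Along a chain of refinements, the increments of the class averages are orthogonal, so their squared norms sum to at most $n$. Hence there is a round $a$ in which the quantities $E_j=\|p^a_j-p^{a-1}_j\|_2^2$ satisfy $\sum_{j<s}E_j\le sn/k$. Fix this round and write $p_j=p^a_j$.

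Call an edge $uv$ \emph{satisfied} in phase $j$ if $p_j(u)+p_j(v)>1-4\beta$. Its \emph{deficit} is $(s-N_{uv})_+$, where $N_{uv}$ is the number of phases in which it is satisfied. Fix a maximum matching $M^*$.

\begin{lemma}\label{lem:deficit}
The total deficit of the edges of $M^*$ is at most $\beta sn$.
\end{lemma}
\begin{proof}
\emph{Active edges.} Let $\cS_j$ be the set of pairs of classes of $\cP^a_j$ whose $p_j$-values sum to at most $1-4\beta$, and let $Z_j=Z_{\cS_j}$. Lemma~\ref{lem:energy}, applied to $p_j$ and $p_{j+1}$, gives
\[
\sum_{j<2m}|Z_j|\le4\beta^{-2}n+40m\gamma n/\beta.
\]

Suppose that an active edge is not satisfied in phase $j$ and has no endpoint in $Z_j$. Then its level rises by $b$ or becomes maximal. This can happen in at most $k-1$ phases. Indeed, an unsatisfied edge that starts phase $j$ at the maximal level belongs to $F_{\cS_j}$, so one of its endpoints is matched. Since $2m-k=s$, the deficit of an active edge is at most the number of sets $Z_j$ that meet it. The active edges of $M^*$ thus contribute at most $\sum_j|Z_j|$.

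\emph{Inactive edges.} Fix $j<s$ and write $\bar p=p^{a-1}_j$. We count the inactive edges $uv\in M^*$, with $u$ on the left, that are not satisfied in phase $j$. At most $\beta^{-2}E_j$ of them have an endpoint at which $|p_j-\bar p|>\beta$. Each of the others has $\bar p(u)+\bar p(v)\le1-2\beta$. So for some integer $0\le i<1/\beta$, it joins the sets
\[
P_i=\{u\text{ left}:\bar p(u)\le i\beta\},\qquad P'_i=\{v\text{ right}:\bar p(v)\le1-(i+1)\beta\}.
\]

These sets are unions of classes of $\cP^{a-1}_j$, and hence of $\cP^{a-1}_s$. So round $a$ applied Lemma~\ref{lem:activate} to them. The resulting witness $h_i$ is constant on the classes of $\cP^a_j$. Lemma~\ref{lem:energy} gives $\|h_i\|_1\le4\beta^{-2}E_j+20\gamma n/\beta$. By Lemma~\ref{lem:activate}(iii), at most $4\|h_i\|_1+o(n)$ inactive edges of $M^*$ join $P_i$ to $P'_i$. Summing over $i$, our count is at most $17\beta^{-3}E_j+81\gamma n/\beta^2$. The deficit of an edge is at most the number of phases $j<s$ in which it is not satisfied, so we may sum this count over $j<s$.

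Since $k\le m\le s$, the total deficit is at most
\[
sn\Big(\frac4{\beta^2k}+\frac{40\gamma}\beta+\frac{17}{\beta^3k}+\frac{81\gamma}{\beta^2}\Big)\le\beta sn.\qedhere
\]
\end{proof}

\subsection{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
\emph{Queries.} By Lemma~\ref{lem:cost}, the final sample costs $\Ot(R^{2m}\Delta/D)=\Ot(\Delta D^{1+\eta})$ queries. Lemma~\ref{lem:activate} is used only when $\Delta>D$, in which case $n/D\le D$. Each of its $O(1)$ applications costs
\[
\Ot(n/D)\cdot(\Delta+R^s\Delta/D)=\Ot(\Delta D^{1+\eta}).
\]
We stop the algorithm if it exceeds these bounds.

\emph{The output is at most $\mu(G)$.} Let $C$ be a minimum vertex cover. By \eqref{eq:witness}, the densities $x_X=|C\cap X|/|X|$ are feasible for \eqref{eq:lp}. Their objective value is at most $|C|+\gamma n=\mu(G)+\gamma n$.

\emph{The output is large.} Let $x$ again be the optimal solution. Choose a uniformly random vertex $v$, and let $\chi=1$ with probability $x(v)$. Apply Lemma~\ref{lem:mart} with $\cF_j$ generated by the class of $v$ in $\cP^a_j$. Define
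\[
Y(v)=\E\Big[s\theta+\sum_{j<2m}\big(g_j(p_j(v))-\theta\big)_+\ \Big|\ v\Big].
\]
Since $s=m+\ell$, the lemma gives
\[
\sum_vY(v)\le\big(\tfrac32m+\tfrac43\ell\big)\|x\|_1=\big(\tfrac32s-\tfrac16\ell\big)\|x\|_1.
\]

For any set $\Sigma$ of at most $s$ phases, we have $Y(v)\ge\sum_{j\in\Sigma}g_j(p_j(v))$. If $uv$ is satisfied in phase $j$, then $g_j(p_j(u))+g_j(p_j(v))\ge1-8\beta$. Hence $Y(u)+Y(v)\ge(1-8\beta)\min\{s,N_{uv}\}$. Summing over $M^*$ and using Lemma~\ref{lem:deficit},
\[
(1-8\beta)\big(\mu(G)-\beta n\big)\le\Big(\frac32-\frac\ell{6s}\Big)\|x\|_1\le\Big(\frac32-\frac\eta{30}\Big)\|x\|_1.
\]
The last step uses $\ell\ge\eta k/3$, which implies $\ell/s\ge\eta/5$. As $\mu(G)\le n/2$, we get $\|x\|_1\ge(2/3+\eta/70)\mu(G)-5\beta n$. The output is at least $\|x\|_1-2\gamma n$, and $5\beta+2\gamma\le\eps$.
\end{proof}

\end{document}
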